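\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The concurrent normals conjecture fails in dimension eight]{The concurrent normals conjecture fails in dimension eight and above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equilibrium points of a convex body are the feet of the normals through its center of mass. The concurrent normals conjecture asserts that every convex body in $\R^n$ has an interior point lying on at least $2n$ normals. We show that it is false for every $n\geq 8$: there are analytic, positively curved convex bodies such that no point of $\R^n$ lies on more than $2n-2$ of their normals. We prove this by constructing a support function with three families of critical spheres, arranged so that no reference point is the center of a sphere from each family. We point out consequences for inhomogeneous bodies and for Lagrangian intersections.
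\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a smooth convex body and let $x$ be an interior point. The \emph{equilibrium points} of $K$ with respect to $x$ are the critical points of the distance from $x$ on the boundary of $K$, that is, the boundary points whose normals pass through $x$. If the shape may be chosen freely, their arrangement is restricted only by topology. In $\R^3$, homogeneous bodies realize all positive numbers of stable and unstable points \cite{VD} and, by the theorem of Domokos, L\'angi and Szab\'o \cite{DLS}, all Morse-Smale complexes.

In \cite[Section 4.2]{DLS} the complementary problem is considered. The shape is fixed, the center of mass moves, and equilibria appear and disappear as it crosses the caustics. The basic question here is how many equilibria can be produced on an \emph{arbitrary} shape. An ellipsoid with distinct axes admits $2n$ and no more. The \emph{concurrent normals conjecture} \cite[Problem A3]{CFG} states that no shape admits fewer: every convex body in $\R^n$ should have an interior point lying on normals from $2n$ distinct boundary points.

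The conjecture holds in the plane. It was proved for $n=3$ by Heil \cite{Heil1}, \cite{Heil2}, and for $n=4$ and $C^{1,1}$ boundaries by Pardon \cite{Pardon}. It holds for centrally symmetric bodies in all dimensions \cite{Kuiper}. Points lying on six normals were studied further in \cite{MM} and \cite{GP}. For polytopes one even has $2n+2$ concurrent normals \cite{NPS}, and $2n+4$ for generic simple polytopes if $n\geq3$ \cite{NP}. The general case is listed as open in \cite{DRE} and \cite{Siersma}. Our main result is the following.

\begin{thm}\label{thm:main}
For every $n\geq 8$ there is a convex body $K\subset\R^n$, with real analytic boundary of positive curvature, such that every point of $\R^n$ lies on the normals of at most $2n-2$ boundary points. The body can be chosen arbitrarily close to a ball, and the bound persists under $C^\infty$-small perturbations of $K$.
\end{thm}

To explain the idea, recall that the normals through $x$ correspond to the critical points on $\S^{n-1}$ of $h_K(p)-x\cdot p$, where $h_K$ is the support function (cf.\ \cite{GP}, \cite{DRE}). Let $n=8$, and consider an ellipsoid whose axes have multiplicities $3,2,3$. At its center the critical set is $\S^2\sqcup\S^1\sqcup\S^2$, and a small quadratic perturbation splits this set into $6+4+6=16$ points.

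We deform the support function so that the three spheres are never critical for the same $x$. For this we dig a narrow valley along the first sphere. Tilting the bottom of the valley moves that sphere to a position of $x$ at which the circle lies on the wall of the valley. There the circle disappears under a very small displacement of $x$, and a slight shift of the third sphere separates it from the circle. The valley creates extra critical points, but never more than $14$ occur together. Most of the work lies in checking this for every $x$, including the positions where spheres merge or shrink to points. Creating exactly spherical pieces first and splitting them afterwards is also the order followed in \cite{DLS}, although the constructions are different.

The paper is organized as follows. In Section~\ref{sec:prelim} we introduce our counting tools and derive Theorem~\ref{thm:main} from the main lemma, Lemma~\ref{lem:main}. In Section~\ref{sec:proof} we prove that lemma in three steps, stated as Lemmas~\ref{lem:model}, \ref{lem:valley} and \ref{lem:split}. Section~\ref{sec:summary} contains consequences and remarks.

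\section{Preliminaries and the proof of Theorem~\ref{thm:main}}\label{sec:prelim}

The \emph{multiplicity} of a zero of a smooth map $\Phi:\R^p\to\R^q$, $q\geq p$, is the dimension of the algebra of germs at that point modulo the components of $\Phi$. From now on, \emph{solutions and critical points are counted with multiplicity}, unless stated otherwise. We use the following standard facts (cf.\ \cite{AGV}, \cite{GG}).
\begin{itemize}
\item[(M1)] Multiplicity is unchanged by coordinate changes and by eliminating unknowns with the Implicit Function Theorem. For $p=q$ it equals $1$ exactly at nondegenerate zeros, and for $p=q=1$ it is the order of vanishing.
\item[(M2)] If $p=q$ and one equation is a product, the multiplicity is the sum of the multiplicities obtained from the factors.
\item[(M3)] If $\Phi_i\to\Phi$ in $C^\infty$ near a zero of multiplicity $m<\infty$, then, for large $i$, $\Phi_i$ has at most $m$ zeros near that point.
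\end{itemize}
For (M3), one embeds a subsequence in a smooth one-parameter family and applies Malgrange's Preparation Theorem. In limiting arguments we pass to subsequences without mention.

Our first lemma is a version of the classical secular equation (cf.\ \cite{Golub}).

\begin{lem}\label{lem:secular}
Let $a_1,\dots,a_p$ be distinct, and let $\Phi(z,\tau)\in\R^q$ and $S(z,\tau)\in\R$ be smooth, where $z\in\R^q$, $q\geq0$. Assume that the system
\[
\Phi=0,\qquad (a_j-\tau)v_j=y_j\quad(1\leq j\leq p),\qquad |v|^2=S
\]
has solutions with $(z,\tau)=(z_0,\tau_0)$. Then their number is the multiplicity of $(z_0,\tau_0)$ as a solution of $\Phi=E=0$, where
\[
E=\prod_j(a_j-\tau)^2\cdot\Big(S-\sum_j\frac{y_j^2}{(a_j-\tau)^2}\Big).
\]
\end{lem}

\begin{proof}
If $\tau_0$ is not one of the $a_j$, eliminate $v$. If $\tau_0=a_i$, then $y_i=0$. Eliminating the other coordinates leaves $\Phi=(\tau-a_i)v_i=v_i^2-g=0$, where $E$ is a unit times $(\tau-a_i)^2g$. By (M2), both numbers equal twice the multiplicity of $(\Phi,\tau-a_i)$ plus that of $(\Phi,g)$.
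\end{proof}

\begin{rem}\label{rem:ellipse}
In particular, a quadratic polynomial whose quadratic part has distinct eigenvalues has at most $2p$ critical points on a round sphere in $\R^p$. Write $\omega=(\cos\phi,\sin\phi)$. By (M3) and compactness, a function $\zeta\cdot\omega+\gamma\cos^2\phi$ still has at most $4$ critical points after a perturbation that is $C^\infty$-small compared with $|\zeta|+|\gamma|>0$.
\end{rem}

Set $b=n-3\geq5$. We write points of $\S^{b+1}$ as $(u,v)$, with $u=(e,w)\in\R^2$ and $v\in\R^b$. We write reference points as $x=(\xi,y)$, with $\xi=(\xi_1,\xi_2)\in\R^2$ and $y\in\R^b$. For a smooth function $h(e,v)$ on $\R^{b+1}$, define two numbers.
\begin{itemize}
\item $C(x)$ is the number of critical points of $h(e,v)-\xi\cdot u-y\cdot v$ on $\S^{b+1}$.
\item If $\xi_2=0$, then $D(x)$ is the number of solutions of $\nabla h=(\xi_1,y)$ with $e^2+|v|^2\leq1$. If $\xi_2\neq0$, then $D(x)=0$.
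\end{itemize}
Our main lemma bounds these together.

\begin{lem}\label{lem:main}
For every $b\geq5$ there is a smooth function $h$ such that $C(x)+2D(x)\leq 2b+5$ for all $x$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write points of $\S^{n-1}$ as $(z,w_1,w_2)$ with $z=(e,v)$, and let $f_\theta=h(z)+\theta w_2^2/2$. We claim that for small $\theta>0$, each difference of $f_\theta$ and a linear function has at most $2b+5$ critical points.

Large linear functions give two nondegenerate critical points. So let $\theta\to0$, and let the coefficients of the linear function tend to $(x',x'')\in\R^{b+1}\times\R^2$. Apply Lemma~\ref{lem:secular} to the Lagrange equations, with $(a_1,a_2)=(0,\theta)$ and $S=1-|z|^2$. The resulting systems tend to
\[
\nabla h-\tau z=x',\qquad \tau^2\big(\tau^2(1-|z|^2)-|x''|^2\big)=0,
\]
and limits of critical points satisfy $|z|\leq1$. By Lemma~\ref{lem:secular}, the second factor gives $C(x)$ such solutions, where $(\xi_1,y)=x'$ and $\xi_2=|x''|$. A limit of critical points can have $\tau=0$ only if $x''=0$, so the factor $\tau^2$ adds at most $2D(x)$. The claim follows from (M2) and (M3).

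By (M3), the bound $2b+5=2n-1$ holds for all functions near $f_\theta$, among them a polynomial $f$. If there were $2n-1$ distinct critical points, all would be nondegenerate. This is impossible, since the Euler characteristic of a sphere is even. Hence there are at most $2n-2$ distinct critical points. Finally, for small $\eps>0$, $1+\eps f$ is the support function of an analytic body of positive curvature, and this body has the required properties.
\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:proof}

We first describe the construction and state the three lemmas. Let $l=b-2\geq3$, write $v=(v',v'')\in\R^2\times\R^l$ and similarly $y=(y',y'')$, and put $s=|v|^2$.

Let $F_0=|v''|^2/2-|v|^4/4$. Fix a smooth function $\chi(t',p)$ on $\R\times\R^2$, radial in $p$, which equals $1$ where $\max(|t'-\frac34|,|p|)\leq\frac1{200}$ and vanishes where this maximum is at least $\frac1{100}$. For small $\eta>0$ and $|v|\leq1$, define $g_\eta$ by
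\begin{equation}\label{eq:canal}
F_0+g_\eta=\min_{t',p}\Big(\frac{t's}2+p\cdot v'+\frac{(1-t')^2}4+\frac{|p|^2}2+\eta\chi(t',p)v_b\Big).
\end{equation}
For $\eta=0$ the minimum is attained at $(1-s,-v')$ and equals $F_0$. Hence $g_\eta$ is smooth, radial in $v'$, and supported in
\[
U=\big\{|v'|\leq\tfrac1{100},\ |s-\tfrac14|\leq\tfrac1{100}\big\}.
\]
It tends to $0$ in $C^\infty$ as $\eta\to0$, and we extend it by zero. Formula \eqref{eq:canal} is the classical envelope construction of canal hypersurfaces: it shifts a family of critical spheres while keeping them round.

Let $\rho=\eta^4$. Let $\chi_1\geq0$ be smooth, equal to $1$ on $(-\infty,4]$ and to $0$ on $[5,\infty)$. For small $\kappa>0$, put $a_j=\kappa j$ for $j\leq2$ and $a_j=1+\kappa j$ for $j\geq3$. On $\{s>\rho\}$ define
\[
F=\frac12\sum_j a_jv_j^2-\frac{s^2}4+g_\eta+\psi(s),\qquad 2\psi'(s)=\frac{\rho\,\chi_1(s)}{s-\rho}.
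\]

\begin{lem}[Local model]\label{lem:model}
Let $A>0$. If $\eta$ is sufficiently small, and then $\kappa$ is sufficiently small, the following holds for $|t|+|y|\leq A$. The function $F-ts/2-y\cdot v$ has at most $2b+2$ critical points, and at most $2b-2$ if $t=\frac34$.
\end{lem}

Next we place a small copy of this model along the circle $v=0$ of $\S^{b+1}$ and fill in its singularity. For small $\delta>0$, set
\[
r=\delta\sqrt\rho,\qquad \Lambda=\delta^{-10},\qquad M=\Lambda r^2,\qquad L=2+\tfrac34\delta^2 .
\]
Let $\lambda(s)$ be the positive root of
\begin{equation}\label{eq:lambda}
\lambda\,(\lambda/\Lambda+s-r^2)=\rho\delta^4,
\end{equation}
and let
\[
H(v)=\frac12\sum_j(2+\delta^2a_j)v_j^2+\delta^4g_\eta(v/\delta)+\Psi(s),\qquad 2\Psi'(s)=\chi_1(s/\delta^2)\lambda(s).
\]
Let $\sigma_0(s)=L\chi_2(s/r^2)$, where $\chi_2$ is a fixed smooth nondecreasing function, equal to $-1$ on $(-\infty,\frac18]$ and to $0$ on $[\frac14,\infty)$. We put
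\[
h_0=H+\sigma_0e,\qquad \alpha=|\xi|,
\]
and call $\{|v|\leq r/2\}$ the \emph{core}. The term $\sigma_0e$ is the tilt of the bottom of the valley.

The parameters run through a sequence with $A\to\infty$ and $\eta,\kappa\to0$ as in Lemma~\ref{lem:model}, and with $\delta\leq\rho$ sufficiently small in terms of $A,\eta,\kappa$. Then $\delta^2/r\to0$ and $Mr^2\to\infty$. In the variable $\hat v=v/r$, up to additive constants,
\begin{equation}\label{eq:core}
\frac{H}{Mr^2}\longrightarrow\frac{|\hat v|^2}2-\frac{|\hat v|^4}4\quad\text{in $C^\infty$ on }\{|\hat v|^2\leq0.3\},
\end{equation}
and the limit has positive definite Hessian on this ball.

\begin{lem}[Valley]\label{lem:valley}
For all sufficiently late terms of the sequence, the following hold for every $x$.
\begin{enumerate}
\item[(i)] If $\alpha\geq3$, then $h_0-\xi\cdot u-y\cdot v$ has at most $2b+3$ critical points on $\S^{b+1}$.
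\item[(ii)] If $0<\alpha\leq3$, it has at most $2b+3$ critical points outside the core. If also $|y|\geq r/2$ or $\alpha=L$, it has at most $2b-1$ there.
\item[(iii)] The solutions of $\nabla H=y$ in $\{|v|\leq1\}$ have distinct norms. If $|y|\geq Mr/10$, there are at most two. If $|y|\leq Mr/10$, there is one in the core, it satisfies $|v|\leq r/5$, and there are at most two others. If $|y|<r/2$, there are no others.
\end{enumerate}
\end{lem}

It remains to split the circles of critical points. Let $\sigma_1(s)$ be smooth and nondecreasing, equal to $s$ for $s\leq\frac14$, and constant for $s\geq\frac12$. Let $d(s)\geq0$ be smooth, equal to $1$ for $s\leq0.3r^2$ and for $s\geq\frac14$, and zero near all points where the Hessian of $H$ is not positive definite.

\begin{lem}[Splitting the circles]\label{lem:split}
Fix a sufficiently late term of the sequence. Then for small $\eps>0$ the function
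\[
h=H+\sigma e-\tfrac12\eps^2d\,e^2,\qquad \sigma=\sigma_0+\eps\sigma_1,
\]
satisfies $C(x)+2D(x)\leq2b+5$ for all $x$.
\end{lem}

Lemma~\ref{lem:split} implies Lemma~\ref{lem:main}.

\subsection{Proof of Lemma~\ref{lem:model}}

Suppose that the assertion fails. Then there are values $\eta\to0$, and for each of them a sequence of violations with $\kappa\to0$ and $(t,y)\to(t_\eta,y_\eta)$. We may assume that $(t_\eta,y_\eta)\to(t_0,y_0)$. When we let $\eta\to0$, we use a sufficiently late violation for each $\eta$.

The critical points stay bounded. We call them \emph{inner} if they tend to the origin as $\eta\to0$, and \emph{outer} otherwise. Outside $U$ their equations are
\begin{equation}\label{eq:model}
(a_j-\tau)v_j=y_j,\qquad \tau=t+s-\chi_1(s)\lambda,
\end{equation}
where, in this subsection only, $\lambda=\rho/(s-\rho)$.

\emph{Step 1: outer points.} Their limits solve \eqref{eq:model} with $\kappa=\lambda=0$ and $(t,y)=(t_0,y_0)$. The solutions of this limit system with a given $\tau=\tau_0$ form a point or a sphere $O$, which is either contained in $U$ or disjoint from it. We show that if $O\neq\{0\}$, the number of critical points tending to $O$ is at most the order of $\tau_0$ as a zero of
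\[
E_0=\tau^4(1-\tau)^{2l}\Big(\tau-t_0-\frac{|y_0'|^2}{\tau^2}-\frac{|y_0''|^2}{(1-\tau)^2}\Big).
\]

If $O\cap U=\emptyset$, this follows from Lemma~\ref{lem:secular} and (M3).

Let $O\subset U$ and $\tau_0\neq1$. Write $F_0+g_\eta+\psi=\varphi(|v'|^2,v'')$ and put $\tau=t-2\partial_1\varphi$. This equation and the $v''$-equations can be solved for $|v'|^2$ and $v''$ in terms of $\tau$, since that is so in the limit, where
\[
|v'|^2=\tau-t_0-\frac{|y_0''|^2}{(1-\tau)^2}.
\]
Now apply Lemma~\ref{lem:secular} to $v'$, and then (M3).

Let $O\subset U$ and $\tau_0=1$, so that $y_0''=0$ and the order of the zero is at least $2l$. First take $\kappa=0$. If $(t',p)$ is the minimizer in \eqref{eq:canal} and $\mathbf n$ is the last basis vector, the equations are
\[
\theta v'+p=y',\qquad \theta v''+\eta\chi(t',p)\mathbf n=y'',\qquad\text{where }\ \theta=t'+\lambda-t.
\]
The function $\chi(t',p)$ is constant near $O$ if $t_0=\frac34$ and $y_0=0$. In general, we absorb $\lambda$ into the minimization, as follows.

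Near $U$ the function $s/2-s^2/4+\psi(s)$ is strictly concave. Hence it can be written as $\min_{t'}(t's/2+\Gamma(t'))$, where $\Gamma\to(1-t')^2/4$ in $C^\infty$ near the relevant values of $t'$, up to a constant. \emph{We take the final definition of $g_\eta$ to be \eqref{eq:canal} with $\Gamma(t')$ in place of $(1-t')^2/4$ and $F_0+\psi$ in place of $F_0$}, using the local minimum near $U$. Enlarging $U$ slightly, all the properties of $g_\eta$ listed after \eqref{eq:canal} remain valid, and only these are used elsewhere. With this definition the equations above hold with $\theta=t'-t$.

Near $O$ we use $\theta$, $p$ and $v''/|v''|$ as coordinates. The first equation determines $p=y'+O(\theta)$, and the second becomes
\[
\theta V=Y,\qquad Y=y''-\eta\chi(t,y')\mathbf n,
\]
where $V=v''+O(\eta)$ in $C^\infty$. If $Y\neq0$, the condition $V/|V|=\pm Y/|Y|$ determines $v''/|v''|$ as a function of $\theta$, and then $\theta|V|=\pm|Y|$ determines $\theta$. Thus there are two solutions, both nondegenerate.

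If $Y=0$, the solutions form the nondegenerate critical manifold $\Sigma=\{t'=t,\ p=y'\}$. Its equations are
\[
s/2+\Gamma'(t)+\eta\,\partial_{t'}\chi(t,y')\,v_b=0,\qquad v'+y'+\eta\,\partial_p\chi(t,y')\,v_b=0 .
\]
So $\Sigma$ is a round sphere in an affine $l$-plane nearly parallel to $\R^l$.

Now fix $\eta$ and let $\kappa\to0$. If $Y$ has a nonzero limit, there are two critical points near $O$. If $Y\to0$, we eliminate the directions normal to $\Sigma$. Up to a constant, this leaves the restriction to $\Sigma$ of
\[
\frac\kappa2\sum_j jv_j^2-Y\cdot v''+o(\kappa+|Y|).
\]
The quadratic form has distinct eigenvalues on the plane of $\Sigma$. By Remark~\ref{rem:ellipse} and (M3), there are at most $2l$ critical points.

It follows that there are at most $\deg E_0=2b+1$ outer points. If $t_0>0$, there are at most $2l+1$. Indeed, in this case $\tau_0>0$. If $y_0''=0$, the last factor of $E_0$ is increasing on $(0,\infty)$. If $y_0''\neq0$, it is strictly concave on $(0,1)$, increasing on $(1,\infty)$, and has a double pole at $1$.

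\emph{Step 2: points in $\{s<4\}\setminus U$.} Here $s=S(\tau)$ is the larger root of
\begin{equation}\label{eq:hyperbola}
(s-\rho)(s+t-\tau)=\rho .
\end{equation}
Fix $\eta$ and let $\kappa\to0$. The function $E$ of Lemma~\ref{lem:secular} tends to
\[
\tau^4(1-\tau)^{2l}(S-G),\qquad G=\frac{|y_\eta'|^2}{\tau^2}+\frac{|y_\eta''|^2}{(1-\tau)^2}.
\]
Substitute $G$ for $s$ in \eqref{eq:hyperbola} and clear denominators. The resulting equation has degree $9$ if $y_\eta'$ and $y_\eta''$ are both nonzero, and degree $5$ if exactly one is. The function $S-G$ is positive near $\pm\infty$ and its poles are double, so it has an even number of zeros. Hence it has at most $8$ or $4$ zeros, respectively, and it has none if $y_\eta=0$.

Critical points can have $\tau\to0$ only if $y_\eta'=0$, and $\tau\to1$ only if $y_\eta''=0$. Therefore the region contains at most $8$ critical points if $y_\eta''\neq0$, and at most $2l+4$ if $y_\eta''=0$.

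If $y_0=0$ and $0<t_0<1$, it follows that \emph{there are at most $6$ inner points}. Indeed, inner points have $\tau\leq t_0+o(1)$. If $y_\eta''=0$, we may omit the $2l$-fold zero $\tau=1$. If $y_\eta''\neq0$, we may omit two zeros of $S-G$ close to its pole at $1$.

\emph{Step 3: inner points.} For these, $s=\rho(1+1/\lambda)\to0$. Assume either that $y_0\neq0$, or that $t_0\notin\{0,1\}$ and $|y|/\sqrt\rho\to\infty$. By \eqref{eq:model}, $\lambda\to\infty$ or $\lambda\to0$, and the latter is impossible if $y_0\neq0$. The equation for $\lambda$ is
\[
\frac1s\sum_j\frac{y_j^2}{(a_j-t-s+\lambda)^2}=1 .
\]
The logarithmic derivative of the left side with respect to $\log\lambda$ tends to $-2$ in the range $\lambda\to\infty$, and to $1$ in the range $\lambda,s\to0$. So there is at most one inner point under the first assumption, and there are at most two under the second.

Next let $t_0\leq-3$ and $|y|=O(\sqrt\rho)$. Then $\lambda$ stays in a compact subset of $(0,\infty)$, and the limit equation has the form
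\[
\sum_j\frac{\hat y_j^2\lambda}{(\lambda+c_j)^2}-\lambda-1=0,\qquad c_j\in\{-t_0,\,1-t_0\}.
\]
The function $\lambda/(\lambda+c)^2$ is strictly concave on $(0,2c)$ and decreasing on $[c,\infty)$. Since $1-t_0<-2t_0$, there are again at most two inner points.

\emph{Step 4: the count.} If $y_0\neq0$, there are at most $1+(2b+1)$ critical points, and at most $1+(2l+1)=2b-2$ if $t=\frac34$. Let $y_0=0$.
\begin{itemize}
\item If $t_0\leq-3$, there are at most $4+2l$ outer and $2$ inner points.
\item If $-3<t_0\leq0$ or $t_0\geq1$, all critical points are covered by Step 2, so there are at most $2l+4$.
\item If $0<t_0<1$, there are at most $2l$ outer and $6$ inner points.
\end{itemize}
In each case the total is at most $2l+6=2b+2$.

Finally, let $t=\frac34$ and $y_0=0$, so that $\chi(t,y')=1$. If $y_\eta''\neq\eta\mathbf n$, Step 1 gives only two outer points, and the total is at most $8\leq2b-2$. If $y_\eta''=\eta\mathbf n$, then $|y|/\sqrt\rho\to\infty$. Step 3 gives at most two inner points, and the total is at most $2l+2=2b-2$. Thus there are no violations. \qed

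\subsection{Proof of Lemma~\ref{lem:valley}}

We take an arbitrary sequence of points $x$, one for each term of the sequence of parameters. With $\mathbf e=(1,0)$, the Lagrange equations are
\begin{equation}\label{eq:lagrange}
\sigma_0\mathbf e-\xi=\tau u,\qquad \nabla H+2e\sigma_0'v-\tau v=y .
\end{equation}
At the points counted in (i) and (ii) we have $\xi\neq\sigma_0\mathbf e$. Hence
\[
\tau=\pm\frac{|\xi-\sigma_0\mathbf e|}{\sqrt{1-s}},
\]
and for each sign $u$ and $\tau$ are smooth functions of $s$. We call a solution \emph{positive} or \emph{negative} accordingly, and put $c=2\mp\alpha$. Part (iii) is treated at the same time, with $\tau=0$, $c=2$ and $\sigma_0$ omitted.

We call a sign \emph{regular} if $|c|/\delta^2+|y|/\delta^3\to\infty$. Only the positive sign can fail to be regular.

\emph{Step 1: the nonregular case.} Here $t=(\alpha-2)/\delta^2$ and $y/\delta^3$ are bounded. For a positive solution outside the core, $\tau-2\geq s-O(\delta^2)$. So \eqref{eq:lagrange} gives $|v|=O(\delta)$, and then $\lambda/\delta^2=O(\rho^{-1/2})$. By \eqref{eq:lambda}, $v/\delta$ lies in a compact subset of the domain of $F$ that depends only on $A$ and $\eta$.

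On this set $\tau=2+\delta^2(t+|v/\delta|^2)+O(\delta^4)$. As $\delta\to0$ with the other parameters fixed, the second equation of \eqref{eq:lagrange}, divided by $\delta^3$, tends in $C^\infty$ to the critical point equation of Lemma~\ref{lem:model}. We choose $\delta$ small enough for (M3) to apply uniformly on $|t|+|y|/\delta^3\leq A$. Then there are at most $2b+2$ positive solutions outside the core, and at most $2b-2$ if $\alpha=L$.

In Steps 2 and 3 the sign is regular. We call solutions \emph{near} if $|v|=O(r)$ and \emph{far} if $|v|/r\to\infty$. Put $\nu=|c|+|y|/r$, so that $\nu/\delta^2\to\infty$, and let
\[
c/\nu\to\tilde c,\qquad y/(r\nu)\to\tilde y,\qquad \nu/M\to\beta\in[0,\infty].
\]
Then $|\tilde c|+|\tilde y|=1$.

\emph{Step 2: far solutions.} We compare $H$ with $H_q=\frac12\sum(2+\delta^2a_j)v_j^2$. Their gradients agree for $|v|\geq3\delta$. In the far range, $\nabla H-2v=O(\delta^2|v|)$, with derivative $O(\delta^2)$.

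If a far solution has $|v|=O(\delta)$, regularity implies $|c|/\delta^2\to\infty$. Then, for both $H$ and $H_q$, there is exactly one far solution of this sign with $|v|=O(\delta)$. It is nondegenerate and asymptotic to $y/c$. Hence the far solutions are no more numerous than the solutions for $H_q$.

By Lemma~\ref{lem:secular}, the latter are bounded by the roots of the polynomial of degree $2b+2$ obtained from
\[
\frac{\alpha^2}{\tau^2}+\sum_j\frac{y_j^2}{(2+\delta^2a_j-\tau)^2}=1 .
\]
One root is negative, so there are \emph{at most $2b+1$ positive far solutions}. If $|y|>2\delta^2$, no solution has $\tau\in[2,2+2\delta^2]$. By convexity and monotonicity of the left side, there are then \emph{at most $4$ far solutions of both signs together}. In (iii) there is at most one far solution, asymptotic to $y/2$.

For negative solutions, for positive solutions with $c<0$, and in (iii), we have $|2-\tau|\geq|c|$. In these cases a far solution can exist only if $\tilde c=0$.

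\emph{Step 3: near solutions.} We use $\hat v=v/r$ and $\tilde\lambda=\lambda/\nu$ as unknowns, and \eqref{eq:lambda} as an extra equation. The terms involving $\sigma_0$ occur only in the core, where $\lambda\geq M/2$. They change the coefficient of $v$ by $O(r^{-2})=o(M)$, so they disappear in all the limits below.

If $\beta=0$, then by \eqref{eq:core} the core contains one solution of the given sign, and it has $\hat v\to0$. This solution is needed only in (i) and (iii). For all other near solutions $\tilde\lambda$ is bounded, and the equations tend to
\begin{equation}\label{eq:near}
(\tilde c+\tilde\lambda)\hat v=\tilde y,\qquad \tilde\lambda\,(\beta\tilde\lambda+|\hat v|^2-1)=0,\qquad \tilde\lambda\geq0 .
\end{equation}
For $\beta=\infty$ the second equation is read as $\tilde\lambda^2=0$.

Let $\tilde y\neq0$. A factor $\tilde\lambda$ gives at most one solution, and none if $\tilde c=0$. The other factor gives the roots of $(\tilde c+\tilde\lambda)^2(1-\beta\tilde\lambda)=|\tilde y|^2$, one of which is smaller than $-\tilde c$. Thus:
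\begin{itemize}
\item If $\beta=0$, there are at most $3$ near solutions outside the core. There are at most $2$ if $\tilde c\geq0$, and at most $1$ if $\tilde c=0$.
\item If $\beta>0$, there are at most $4$ near solutions in all, and at most $2$ if $\tilde c=0$.
\end{itemize}

If $\tilde y=0$ and $\tilde c=1$, there is only one near solution, and it has $\hat v\to0$.

If $\tilde y=0$ and $\tilde c=-1$, we show that there are \emph{at most $2b+2$ near solutions}. Apart from at most one nondegenerate solution with $\hat v\to0$, they satisfy $\tilde\lambda\to1$, which requires $\beta\leq1$. By \eqref{eq:lambda},
\[
s=r^2+A_1/\tilde\lambda-A_2\tilde\lambda,\qquad A_1=\rho\delta^4/\nu,\quad A_2=\nu/\Lambda,
\]
and $A_1+A_2=O(r^2)$. The equations are $(\delta^2a_j/\nu-T)v_j=y_j/\nu$, where
\[
T=(\tau-2-\lambda-2e\sigma_0')/\nu=1-\tilde\lambda+o(1)
\]
in $C^\infty$ near $\tilde\lambda=1$. Hence $s=S(T)$, and $(S-S(0))/(A_1+A_2)$ tends to a function $\hat S$ with a simple zero at $0$. After normalization, the function $E$ of Lemma~\ref{lem:secular} tends to
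\[
(c_0+c_1\hat S(T))\,T^{2b}-P(T),
\]
where $P$ is a polynomial of degree at most $2b-2$, and $c_0,c_1,P$ are not all zero. This limit vanishes at $0$ to order at most $2b+1$, which proves the bound.

\emph{Step 4: the count.} (i) Both signs are regular. If $|y|/(r\alpha)$ is bounded away from zero, then $\tilde y\neq0$ for both signs, and there are at most $4+4+4\leq2b+3$ solutions. Otherwise $\tilde y=0$ for both signs. There are then no far solutions, and at most $1+(2b+2)$ near ones.

(ii) Suppose that $|y|/r$ is bounded away from zero. Both signs are regular with $\tilde y\neq0$, and $\beta>0$ implies $\tilde c=0$. Outside the core there are at most $3$ positive near solutions, $2$ negative near solutions and $4$ far solutions. The total is at most $9\leq2b-1$.

Suppose that $y=o(r)$. Then there is no negative solution outside the core. If the positive sign is not regular, Step 1 applies. If it is regular, then $\beta=0$, and there are at most $2+(2b+1)$ solutions outside the core if $\tilde c\geq0$, and at most $2b+2$ if $\tilde c<0$.

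In the regular case with $\alpha=L$ we have $|y|/\delta^3\to\infty$ and $\tilde c=0$, so there is at most one near solution outside the core. A positive solution for $H_q$ with $\tau\leq2+2\delta^2$ would have $|v|=O(\delta)$ and $y=O(\delta^3)$. So there is also at most one far solution.

(iii) Two solutions with the same value $s_0$ of $s$ are critical points of the strictly convex function $H-\Psi(s)+\Psi'(s_0)s$, so they coincide. If $\beta=0$, Steps 2 and 3 give one solution in the core and at most two others, since a far solution requires $\tilde c=0$. If $\beta>0$, then $|y|\to\infty$ and $\tilde c=0$, so there are at most two solutions, both near. The position of the solution in the core follows from \eqref{eq:core}. Finally, $|\nabla H|\geq|v|$, which gives the last assertion. \qed

\subsection{Proof of Lemma~\ref{lem:split}}

For large $|x|$ we have $C=2$ and $D=0$, uniformly for small $\eps$. So we let $\eps\to0$ and $x\to(\xi^0,y^0)$, and put $\alpha_0=|\xi^0|$. We refer to the points counted by $C$ and $D$ as $C$-points and $D$-points. At a $D$-point,
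\begin{equation}\label{eq:D}
\sigma-\eps^2d\,e=\xi_1,\qquad \xi_2=0 .
\end{equation}
Where $R=\sqrt{1-s}>0$, we write $u=R\omega$. The $C$-points there are the critical points of $H-y\cdot v+W$, where
\[
W=R\,(\sigma\mathbf e-\xi)\cdot\omega-\tfrac12\eps^2dR^2\cos^2\phi .
\]
Note that $W$ depends on $v$ only through $s$.

\emph{Step 1: the core.} We show that if $\alpha_0\leq3$, then \emph{at most four $C$-points and at most one $D$-point tend to the core}.

We work on $\{|\hat v|^2\leq0.3\}$ and differentiate with respect to $\hat v$. Put $\vartheta=1/(Mr^2)$, which is as small as we wish since the term of the sequence is late. By \eqref{eq:core}, $\vartheta H$ is uniformly convex with bounded derivatives. The derivatives of $W$ are bounded as well.

If a $C$-point tends to the core, then $H-y\cdot v$ has a critical point $\hat v_*$ within $O(\vartheta)$ of it. Let $B$ be the Hessian of $\vartheta H$ at $\hat v_*$. Evaluating at this point, put
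\[
\zeta=\xi-\sigma\mathbf e,\qquad \gamma=\vartheta\,\nabla\sigma\cdot B^{-1}\nabla\sigma+\eps^2>0 .
\]
At $\hat v_*$ we have $\nabla W=R\cos\phi\,\nabla\sigma+O(|\zeta|+\eps^2)$. Eliminating $\hat v$ gives, up to a constant,
\[
W-\tfrac12\vartheta\,\nabla W\cdot B^{-1}\nabla W+O\big(\vartheta^2\max_\phi|\nabla W|^2\big).
\]
Hence the reduced function on the circle is
\begin{equation}\label{eq:reduced}
-R\,\zeta\cdot\omega-\tfrac12R^2\gamma\cos^2\phi+O\big(\vartheta(|\zeta|+\gamma)\big),
\end{equation}
with the error estimated in each $C^k$ norm. By Remark~\ref{rem:ellipse}, it has at most four critical points.

For $D$-points, the $v$-equation determines $v$ as a function of $e$. The left side of the first equation in \eqref{eq:D} then has derivative
\[
-\nabla\sigma\cdot(H''+e\sigma'')^{-1}\nabla\sigma-\eps^2<0,
\]
where double primes denote Hessians. So there is at most one $D$-point.

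We record two sharper statements.
\begin{enumerate}
\item[(a)] If $|y^0|\leq Mr/10$ and $\xi^0\neq-L\mathbf e$, only two $C$-points and no $D$-points tend to the core. Indeed, by Lemma~\ref{lem:valley}(iii), such points lie where $\sigma_0=-L$. The two limiting $C$-points have $\omega$ parallel to $\xi^0+L\mathbf e$ and are nondegenerate, and \eqref{eq:D} fails.
\item[(b)] If $\xi^0=0$ and the core contains no solution of $\nabla H=y^0$, no $C$-point tends to the core. Otherwise, in the limit, $\hat v_*$ lies outside the core, and $W$ vanishes near it. By convexity it is the only solution of the $v$-equation in our ball, for every $\phi$, a contradiction.
\end{enumerate}

\emph{Step 2: the other circles.} Let $\xi^0=0$, and let $v_0$ solve $\nabla H=y^0$, with $r/2<|v_0|<1$. Its multiplicity $m$ is $1$ or $2$ by Lemma~\ref{lem:valley}(iii). We show that \emph{at most $4m$ $C$-points and at most one $D$-point satisfy $v\to v_0$}.

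Since $\Psi'\geq0$, the Hessian of $H$ at $v_0$ is positive definite on $v_0^\perp$. So we may eliminate the direction $v/|v|$, on which $W$ does not depend. This replaces $H-y\cdot v$ by a function $G(s)$, whose limit has a critical point of multiplicity $m$ at $s_0=|v_0|^2$. The $D$-points solve
\begin{equation}\label{eq:D2}
\eps\sigma_1-\eps^2d\,e=\xi_1,\qquad G'+\eps\sigma_1'e-\tfrac12\eps^2d'e^2=0 .
\end{equation}

Let $m=1$. Eliminating $s$ gives \eqref{eq:reduced} with error $o(|\zeta|+\eps^2)$ and with
\[
\gamma=\eps^2\big((\sigma_1')^2/G''+d\big).
\]
The factor in parentheses has a nonzero limit. If $G''<0$, then $d=0$ and $\sigma_1'=1$. If $G''>0$, both terms are nonnegative and at least one is positive. So Remark~\ref{rem:ellipse} applies. Eliminating $s$ from \eqref{eq:D2} leaves an equation for $e$ with derivative $-\gamma(1+o(1))$, which has at most one solution.

Let $m=2$. Near $s_0$ we have $d=0$ and $\sigma_1=s$. Thus \eqref{eq:D2} determines first $s$ and then $e$, nondegenerately. For the $C$-points, put $X=s-\xi_1/\eps$ and $Z=\xi_2/\eps$. The $\phi$-equation is
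\[
X\sin\phi+Z\cos\phi=0 .
\]
If $(X,Z)$ stays away from zero at $s=s_0$, the normalized limit of this equation has two simple roots in $\phi$. The $s$-equation tends to $G'=0$, so there are at most four $C$-points.

Otherwise, we replace $s$ by the unknown $\theta=X\cos\phi-Z\sin\phi\to0$, so that $X=\theta\cos\phi$. By the Preparation Theorem, $G'=(X^2+pX+q)/V$, where $p,q\to0$ and $V$ tends to a nonvanishing smooth function. The equations become
\[
\theta\sin\phi+Z=0,\qquad X^2+pX+q+\eps V(R\cos\phi+R'\theta)=0 .
\]
Multiplying the second by $\sin^2\phi$, we see that their ideal also contains
\[
Z^2\cos^2\phi-pZ\cos\phi\sin\phi+q\sin^2\phi+\eps V\sin^2\phi\,(R\cos\phi+R'\theta).
\]
Divide this by $\max(Z^2,|pZ|,|q|,\eps)$ and add it as a third equation. The limit system is
\[
\theta\sin\phi=0,\qquad \theta^2\cos^2\phi=0,\qquad P(\phi)+\theta\,Q(\theta,\phi)=0,
\]
where $Q$ is smooth and $P$ is a nonzero trigonometric polynomial of degree at most $3$.

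Let $\mathcal A$ be the direct sum of the local algebras of this system. Then $\dim\mathcal A/\theta\mathcal A\leq6$. The ideal $\theta\mathcal A$ has one generator and is annihilated by $\theta$ and $\sin\phi$, so its dimension is at most $2$. By (M3), there are at most $8$ $C$-points.

\emph{Step 3: points with $|v|\to1$.} Let $\xi^0=0$. For $s\geq\frac12$, $h$ is a quadratic polynomial in $(e,w,v)$ with the distinct eigenvalues $-\eps^2$, $0$ and $2+\delta^2a_j$. Its polynomial $E$ from Lemma~\ref{lem:secular} tends to
\[
\tau^4\prod_j(2+\delta^2a_j-\tau)^2\cdot\Big(1-\sum_j\frac{(y_j^0)^2}{(2+\delta^2a_j-\tau)^2}\Big).
\]
A $C$-point with $|v|\to1$ can have $\tau\to0$ only if $\nabla H=y^0$ has a solution with $|v|=1$. Hence there are at most $2b$ such $C$-points if $|y^0|<r/2$.

If $|y^0|\geq r/2$, then $\tau$ cannot tend to $[2,2+2\delta^2]$, and outside this interval the last factor has two simple zeros. So there are at most $2$ such $C$-points, or at most $2+4$ if $\nabla H=y^0$ has a solution with $|v|=1$. In the region $s\geq\frac12$ the equations for $D$-points are linear and nonsingular.

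\emph{Step 4: the count.} If $\alpha_0>3$, then $C\leq2b+3$ by Lemma~\ref{lem:valley}(i) and (M3), and $D=0$ by \eqref{eq:D}.

Let $0<\alpha_0\leq3$. By \eqref{eq:D}, all $D$-points tend to the core. If $|y^0|<r/2$ and $\alpha_0\neq L$, then Lemma~\ref{lem:valley}(ii) and (a) give $C\leq(2b+3)+2$ and $D=0$. Otherwise, Lemma~\ref{lem:valley}(ii) and Step 1 give
\[
C+2D\leq(2b-1)+4+2=2b+5 .
\]

Finally, let $\xi^0=0$. For each $C$-point, $v$ tends to the core, to a solution of $\nabla H=y^0$, or to $\{|v|=1\}$. For each $D$-point one of the first two alternatives holds. If $|y^0|<r/2$, then Lemma~\ref{lem:valley}(iii), (a) and Step 3 give $C\leq2+2b$ and $D=0$.

Let $|y^0|\geq r/2$. We first check that $D\leq1$. By Steps 1--3 and Lemma~\ref{lem:valley}(iii), two $D$-points would have different limiting values of $s$. At most one of these values is $\frac14$ or larger, since $\nabla H$ is linear and injective there. The two values of $\sigma$ would then differ by at least a positive multiple of $\eps$, contradicting \eqref{eq:D}.

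If $|y^0|\leq Mr/10$, then Lemma~\ref{lem:valley}(iii), (a) and Steps 2 and 3 give $C\leq2+8+2$. If $|y^0|\geq Mr/10$, then Lemma~\ref{lem:valley}(iii), (b) and Steps 1--3 give $C\leq8+2$. In both cases $C+2D\leq14\leq2b+5$. \qed

\section{Summary and related issues}\label{sec:summary}

\subsection{Inhomogeneous bodies}

The center of mass of a body with positive density is an interior point, and every interior point arises in this way. So Theorem~\ref{thm:main} has the following mechanical form.

\begin{cor}
For every $n\geq8$ there is a smooth convex shape in $\R^n$ that has at most $2n-2$ equilibrium points under every positive mass density.
\end{cor}

In particular, no loading of this shape produces the Morse-Smale complex of a homogeneous ellipsoid with distinct axes. Such shapes form a set with nonempty interior in the $C^\infty$ topology.

\subsection{Lagrangian intersections}

Dimitroglou Rizell and Evans \cite[Section 4]{DRE} restate the conjecture in $T^*\S^{n-1}$, the space of oriented lines. They ask whether it extends to all Lagrangian spheres that are Hamiltonian isotopic to the zero section. For the body of Theorem~\ref{thm:main}, the graph of $dh_K$ is such a sphere, and it meets the graph of the differential of every linear function in at most $2n-2$ points. So the answer is negative for $n\geq8$.

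\subsection{Concluding remarks}

We showed that the concurrent normals conjecture fails in every dimension $n\geq8$. Together with the results of Heil and Pardon, this decides it for smooth bodies in all dimensions except $5$, $6$ and $7$.

Our construction does not reach these three dimensions. If it is carried out with spheres of dimensions $a-1$, $1$ and $l-1$, two of its configurations have $2a+8$ and $2l+8$ critical points. Both numbers are smaller than $2n=2a+2l+4$ only if $a,l\geq3$. We also do not know whether $14$ is the smallest possible bound in $\R^8$.

\end{document}
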